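\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\Po}{Po}
\DeclareMathOperator{\Bin}{Bin}

\begin{document}

\title{On partial covers by complex planks}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
How much of the unit ball of $\C^d$ can be covered by complex planks whose squared radii add up to $W<1$? By the complex plank theorem of Ball, as extended by Glazyrin, Karasev and Polyanskii, some point stays uncovered. We show that at least a $(1-W)^d$ fraction of the ball stays uncovered, so a single central plank is optimal. This settles the complex version of Bezdek's partial covering problem. The proof counts polynomials that vanish to high order along the planks.

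We also prove an analogue of the Harris inequality for polynomial ideals, and use it to obtain a sharp bound in Gaussian space for tubes around complex affine subspaces of any dimensions. As a consequence, the diagonal entries of a Wishart matrix with an even number of degrees of freedom are positively upper orthant dependent, whatever the covariance matrix is.
\end{abstract}

\section{Introduction}

Bang's solution \cite{bang} of Tarski's plank problem says that planks covering a convex body have total width at least the width of the body. Analogous theorems are known for normed spaces \cite{ball-sym}, for zones on a sphere \cite{jp}, and for neighborhoods of algebraic hypersurfaces \cite{gkp1}. Over the complex numbers, the widths are replaced by their squares. A {\it complex plank} of radius $w$ is a set
$$\{z\in\C^d: |\langle z,a\rangle-b|<w\},\qquad |a|=1,\quad b\in\C,$$
and it is {\it central} if $b=0$. Let $B$ and $S$ be the closed unit ball and the unit sphere of $\C^d$. Ball \cite{ball-complex} proved that central complex planks with $\sum_j w_j^2\le 1$ cannot cover $S$. Ortega-Moreno \cite{ortega} found a short proof, which maximizes the product of the functions $|\langle z,a_j\rangle|^{w_j^2}$. Glazyrin, Karasev and Polyanskii \cite{gkp1,gkp2} extended the theorem to zero sets of polynomials, and to covers of $B$ by planks that need not be central.

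Bezdek \cite{bezdek} asked what happens when the planks are too thin to cover everything: among all families of real planks of a given total width, does one central plank cover the most volume of a Euclidean ball? This was recently confirmed by Bakaev and Polyanskii \cite{bp}. Here we study the same problem for complex planks, where to our knowledge it has remained open. Let $u(d,W)$ be the infimum of the fraction of $B$ left uncovered by finitely many complex planks with $\sum_j w_j^2=W\le 1$.

Two bounds are immediate. A single central plank shows $u(d,W)\le(1-W)^d$. On the other hand, if $z$ is uniform in $B$, then the density of $\langle z,a\rangle$ is at most $d/\pi$. So a plank of radius $w$ covers at most a $dw^2$ fraction of $B$, and $u(d,W)\ge 1-dW$. This lower bound says nothing when $W\ge 1/d$. Our first result is that the upper bound is the truth. We write $\sigma$ for the uniform probability measure on $S$.

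\begin{theorem}\label{thm_ball}
Let $P_1,\dots,P_m$ be complex planks in $\C^d$ of radii $w_1,\dots,w_m$, and suppose $W=\sum_j w_j^2\le 1$. Then
$$\vol\Big(B\setminus\bigcup_j P_j\Big)\ge(1-W)^d\vol(B).$$
If $d\ge 2$ and the planks are central, then also
$$\sigma\Big(S\setminus\bigcup_j P_j\Big)\ge(1-W)^{d-1}.$$
Both bounds are attained by central planks with pairwise orthogonal normals. In particular $u(d,W)=(1-W)^d$.
\end{theorem}

We prove this in a stronger form, for neighborhoods of algebraic hypersurfaces (Theorem \ref{thm_poly}). The proof does not use the complex plank theorem, so it also gives a new proof of that result.

Our second result concerns the Gaussian measure $\gamma$ on $\C^d$ with density $\pi^{-d}e^{-|z|^2}$, where much more general sets can be allowed. A set $D\subset[0,\infty)^d$ is a {\it down-set} if $x\in D$ and $0\le y\le x$ (coordinatewise) imply $y\in D$. By a {\it Reinhardt set} we mean a set
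$$\Omega=\{z\in\C^d:(|z_1|^2,\dots,|z_d|^2)\in D\},$$
where $D$ is a relatively open down-set. A {\it motion} is a map $z\mapsto Uz+p$ with $U$ unitary. Images of Reinhardt sets under motions include complex planks, tubes around complex affine subspaces of any dimension, Hermitian ellipsoids and polydiscs.

\begin{theorem}\label{thm_gauss}
For all Reinhardt sets $\Omega_1,\dots,\Omega_m$ and all motions $g_1,\dots,g_m$,
$$\gamma\Big(\C^d\setminus\bigcup_j g_j(\Omega_j)\Big)\ge\prod_j\big(1-\gamma(\Omega_j)\big).$$
In particular, complex planks of radii $w_1,\dots,w_m$ leave uncovered a set of Gaussian measure at least $\exp(-\sum_j w_j^2)$.
\end{theorem}

This has a consequence for real Gaussian vectors. Khatri \cite{khatri} and \v{S}id\'ak \cite{sidak67} proved that $\Prob(|X_j|\le c_j \textrm{ for all } j)\ge\prod_j\Prob(|X_j|\le c_j)$ for every centered Gaussian vector $X$. The companion inequality for the events $|X_j|\ge c_j$ holds for special covariance matrices \cite{khatri}, but it is false in general \cite{sidak71}. It becomes true for every covariance matrix once we add up an even number of independent squares.

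\begin{corollary}\label{cor_wishart}
Let $\nu$ be even, let $X^{(1)},\dots,X^{(\nu)}$ be independent copies of a centered Gaussian vector in $\R^m$, and let $s_j=\sum_{l=1}^{\nu}(X_j^{(l)})^2$. Then for all $c_1,\dots,c_m$,
$$\Prob(s_1\ge c_1,\dots,s_m\ge c_m)\ge\prod_j\Prob(s_j\ge c_j).$$
\end{corollary}

The closest earlier results that we know are the complex Gaussian product inequality of Arias-de-Reyna \cite{arias} and the correlation inequality of Barthe and Cordero-Erausquin \cite{bce} for circularly symmetric plurisubharmonic functions. They apply to moments, whereas the indicator functions considered here are not plurisubharmonic.

The algebraic part of the proof of Theorem \ref{thm_gauss} is a correlation inequality for ideals. For an ideal $I\subset\C[z_1,\dots,z_d]$, let $I_{\le n}$ be the space of its elements of degree at most $n$. For $0<t<1$, define the {\it density} of $I$ by
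$$\delta_t(I)=(1-t)^{d+1}\sum_{n\ge 0}\dim(I_{\le n})\,t^n,$$
so that the whole ring has density $1$.

\begin{theorem}\label{thm_harris}
For all ideals $I,J\subset\C[z_1,\dots,z_d]$ and $0<t<1$,
$$\delta_t(I\cap J)\ge\delta_t(I)\,\delta_t(J).$$
\end{theorem}

For monomial ideals, this is the inequality of Harris \cite{harris} for independent geometric random variables.

Section \ref{sec_ball} treats the ball and the sphere, and proves Theorem \ref{thm_ball}. In Section \ref{sec_gauss} we prove Theorems \ref{thm_harris} and \ref{thm_gauss}, and deduce Corollary \ref{cor_wishart}. We close with the cases that our method does not reach.

\section{Partial covers of the ball and the sphere}\label{sec_ball}

The proofs in \cite{ortega,gkp1,gkp2} locate one uncovered point by maximizing a single weighted product of the defining equations. We use all the polynomial multiples of such a product at once. They form a space of large dimension, and each of them is negligible on the planks, so the uncovered set has to be large. That spaces of polynomials with high vanishing order are negligible on a ``forbidden region'' is well known in complex geometry, see Shiffman and Zelditch \cite{sz}, Berman \cite{berman}, and Ross and Singer \cite{rs}. We need only the following elementary form of this principle.

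For an entire function $f$ on $\C^d$, let $\|f\|^2=\int|f|^2\,d\gamma$. For a finite-dimensional space $V$ of polynomials, put
$$\rho_V(z)=\max\big\{|f(z)|^2e^{-|z|^2}: f\in V,\ \|f\|\le 1\big\}.$$
We write $\Po(\lambda)$ for a Poisson variable with mean $\lambda$, and $dz$ for Lebesgue measure on $\C^d$. A set $A\subset\Z_{\ge0}^d$ is an {\it up-set} if $A+\Z_{\ge0}^d\subset A$.

\begin{lemma}\label{lem_kernel}
The function $\rho_V$ has the following properties.\\
(i) $\int\rho_V(z)\,dz=\pi^d\dim V$.\\
(ii) If every $f\in V$ has degree at most $n$, then $\rho_V(z)\le\Prob(\Po(|z|^2)\le n)$.\\
(iii) Let $g$ be a motion and $A$ an up-set. Suppose that for every $f\in V$, the polynomial $f(g(u))$ is a linear combination of monomials $u^\alpha$ with $\alpha\in A$. Then
$$\rho_V(g(u))\le\Prob(X\in A),$$
where $X$ has independent coordinates $X_l\sim\Po(|u_l|^2)$.
\end{lemma}

\begin{proof}
If $f_1,\dots,f_r$ is an orthonormal basis of $V$, then $\rho_V(z)=e^{-|z|^2}\sum_i|f_i(z)|^2$ by the Cauchy--Schwarz inequality. Integrating gives (i).

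The monomials are orthogonal in $L^2(\gamma)$, and $\|u^\alpha\|^2=\alpha!$. So if $A$ is any set of exponents and $h(u)=\sum_{\alpha\in A}c_\alpha u^\alpha$ is entire, then $\|h\|^2=\sum_\alpha|c_\alpha|^2\alpha!$, and the Cauchy--Schwarz inequality gives
\begin{equation}\label{eq_cs}
|h(u)|^2e^{-|u|^2}\le\|h\|^2\sum_{\alpha\in A}e^{-|u|^2}\frac{|u^\alpha|^2}{\alpha!}=\|h\|^2\,\Prob(X\in A).
\end{equation}
Since $X_1+\dots+X_d\sim\Po(|u|^2)$, the choice $A=\{\alpha:\sum_l\alpha_l\le n\}$ proves (ii).

For (iii), write $g(u)=Uu+p$. Given $f\in V$, consider the entire function
$$h(u)=f(g(u))\exp\big(-\langle Uu,p\rangle-|p|^2/2\big).$$
It satisfies $|h(u)|^2e^{-|u|^2}=|f(g(u))|^2e^{-|g(u)|^2}$, and hence $\|h\|=\|f\|$. Because $A$ is an up-set, all exponents in the Taylor series of $h$ lie in $A$. Now (iii) follows from \eqref{eq_cs}.
\end{proof}

For a non-zero polynomial $f$, let $\mult_p(f)$ be the multiplicity of $f$ at $p$, that is, the smallest degree of a monomial occurring in $f(p+u)$. In the next theorem we remove a ball around every zero, and its squared radius is the weighted multiplicity of that zero.

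\begin{theorem}\label{thm_poly}
Let $f_1,\dots,f_m\in\C[z_1,\dots,z_d]$ be non-zero and let $w_1,\dots,w_m>0$. Suppose $W=\sum_j w_j^2\deg f_j\le 1$, and put $\mu(p)=\sum_j w_j^2\mult_p(f_j)$.\\
(i) The closed set
$$G=\{z\in B:|z-p|^2\ge\mu(p)\textrm{ for all }p\in\C^d\}$$
satisfies $\vol(G)\ge(1-W)^d\vol(B)$.\\
(ii) If $d\ge2$ and every $f_j$ is homogeneous, then the closed set
$$G'=\{z\in S:1-|\langle z,p\rangle|^2\ge\mu(p)\textrm{ for all }p\in S\}$$
satisfies $\sigma(G')\ge(1-W)^{d-1}$.
\end{theorem}

\begin{proof}
We may assume $W<1$. For a large integer $N$, let
$$F=\prod_{j=1}^m f_j^{\lceil Nw_j^2\rceil}.$$
Then $M=\deg F$ equals $NW+O(1)$, and $\mult_p(F)\ge N\mu(p)$ for every $p$.

(i) Let $V$ be the space of polynomials $F(z/\sqrt N)\,q(z)$ with $\deg q\le N-M$, and let $\varphi_N(z)=\rho_V(\sqrt N z)$. Since $\vol(B)=\pi^d/d!$, Lemma \ref{lem_kernel}(i) gives
\begin{equation}\label{eq_mass}
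\int\varphi_N(z)\,dz=\frac{\pi^d}{N^d}\binom{N-M+d}{d}\longrightarrow(1-W)^d\vol(B)
\end{equation}
as $N\to\infty$. By Lemma \ref{lem_kernel}(ii), $\varphi_N\le1$ everywhere. We claim that $\varphi_N(z)\to0$ for every $z\notin G$.

First suppose $r=|z|^2>1$. Lemma \ref{lem_kernel}(ii) and Markov's inequality give
$$\varphi_N(z)\le\Prob(\Po(Nr)\le N)\le r^N\,\E\,r^{-\Po(Nr)}=(re^{1-r})^N.$$
Since $re^{1-r}<1$, this tends to $0$, and it is bounded by the integrable function $|z|^2e^{1-|z|^2}$.

Next suppose $z\in B\setminus G$, and choose $p$ with $|z-p|^2<\mu(p)$. Every element of $V$ vanishes to order at least $N\mu(p)$ at $\sqrt Np$. We apply Lemma \ref{lem_kernel}(iii) with $g(u)=u+\sqrt Np$ and $A=\{\alpha:\sum_l\alpha_l\ge N\mu(p)\}$, and obtain
$$\varphi_N(z)\le\Prob\big(\Po(N|z-p|^2)\ge N\mu(p)\big).$$
This tends to $0$ by Chebyshev's inequality, which proves the claim.

By dominated convergence, the integral of $\varphi_N$ over $\C^d\setminus G$ tends to $0$. Its integral over $G$ is at most $\vol(G)$, so (i) follows from \eqref{eq_mass}.

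(ii) Let $H_n$ be the space of homogeneous polynomials of degree $n$, and let $h_n=\binom{n+d-1}{d-1}$ be its dimension. We equip $H_N$ with the norm $\|\cdot\|_\sigma$ of $L^2(\sigma)$. Its monomials are orthogonal, and $\|z^\alpha\|_\sigma^2=\alpha!/(N!\,h_N)$. So if all exponents of $f\in H_N$ lie in a set $A$ of exponents of total degree $N$, then
\begin{equation}\label{eq_multinomial}
|f(z)|^2\le\|f\|_\sigma^2\;h_N\sum_{\alpha\in A}\frac{N!}{\alpha!}|z^\alpha|^2.
\end{equation}
For $z\in S$, the last sum is the probability of $A$ under the multinomial distribution with $N$ trials and parameters $|z_1|^2,\dots,|z_d|^2$. Define
$$\psi_N(z)=h_N^{-1}\max\{|f(z)|^2:f\in F\cdot H_{N-M},\ \|f\|_\sigma\le1\}.$$
Then $\psi_N\le1$ on $S$ by \eqref{eq_multinomial}. Using an orthonormal basis of $F\cdot H_{N-M}$ as before, we find
$$\int\psi_N\,d\sigma=\frac{h_{N-M}}{h_N}\longrightarrow(1-W)^{d-1}.$$

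Let $z\in S\setminus G'$, and choose $p\in S$ with $1-|\langle z,p\rangle|^2<\mu(p)$. After a unitary change of coordinates, $p=(0,\dots,0,1)$. The multiplicity of a homogeneous polynomial at this point is the minimum of $\alpha_1+\dots+\alpha_{d-1}$ over its monomials. Hence every monomial of every $f\in F\cdot H_{N-M}$ has $\alpha_1+\dots+\alpha_{d-1}\ge N\mu(p)$, and \eqref{eq_multinomial} gives
$$\psi_N(z)\le\Prob\big(\Bin(N,1-|\langle z,p\rangle|^2)\ge N\mu(p)\big)\longrightarrow0.$$
Dominated convergence now yields $\sigma(G')\ge(1-W)^{d-1}$.
\end{proof}

Theorem \ref{thm_ball} is the case of linear polynomials.

\begin{proof}[Proof of Theorem \ref{thm_ball}]
Write $P_j=\{z:|f_j(z)|<w_j\}$ with $f_j(z)=\langle z,a_j\rangle-b_j$. If $z\in P_j$, its orthogonal projection $p$ onto the hyperplane $f_j=0$ satisfies $|z-p|^2<w_j^2\le\mu(p)$. So $G$ is disjoint from all the planks, and the first bound follows.

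Suppose the planks are central and $z\in S\cap P_j$. Since $|\langle z,a_j\rangle|<w_j\le 1$, the projection of $z$ onto $a_j^\perp$ is non-zero. Let $p$ be the unit vector in its direction. Then
$$1-|\langle z,p\rangle|^2=|\langle z,a_j\rangle|^2<w_j^2\le\mu(p).$$
So $G'$ is disjoint from all the planks, and the second bound follows.

For the equality cases we may take $P_j=\{z:|z_j|<w_j\}$, where $m\le d$. The map $z\mapsto(|z_1|^2,\dots,|z_d|^2)$ sends the uniform distribution on $B$ to the uniform distribution on the simplex $\{x\ge0:\sum_l x_l\le1\}$. It sends $\sigma$ to the uniform distribution on the facet $\sum_l x_l=1$. In both cases, the conditions $x_j\ge w_j^2$ for $j\le m$ cut out a homothetic copy with ratio $1-W$.
\end{proof}

\section{Partial covers of Gaussian space}\label{sec_gauss}

The bound in Theorem \ref{thm_gauss} is attained when the motions are the identity and the sets $\Omega_j$ depend on disjoint sets of coordinates. So the theorem says that no arrangement covers more than independent sets would.

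In the previous section, the dimension of the space $V$ was easy to compute because $V$ consisted of the multiples of one polynomial. A Reinhardt set corresponds instead to an ideal that is usually not principal, and we need a lower bound on the size of an intersection of such ideals. This is the purpose of Theorem \ref{thm_harris}.

Fix $0<t<1$, and let $T=\C[z_0,z_1,\dots,z_d]$. If $R$ is a quotient of a polynomial ring by a homogeneous ideal, let $H(R)=\sum_n\dim(R_n)t^n$ be the value of its Hilbert series at $t$. The series converges because $\dim(R_n)$ grows at most polynomially. The next lemma uses the standard reduction to the diagonal, see Serre \cite{serre}.

\begin{lemma}\label{lem_diagonal}
For all homogeneous ideals $\mathfrak a,\mathfrak b\subset T$,
$$H\big(T/(\mathfrak a+\mathfrak b)\big)\ge(1-t)^{d+1}H(T/\mathfrak a)\,H(T/\mathfrak b).$$
\end{lemma}

\begin{proof}
If $x\in R$ is homogeneous of degree $1$, then $\dim(R/xR)_n\ge\dim R_n-\dim R_{n-1}$ for every $n$. Multiplying by $t^n$ and summing, we get
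\begin{equation}\label{eq_linear}
H(R/xR)\ge(1-t)H(R).
\end{equation}
Take $R=(T/\mathfrak a)\otimes_{\C}(T/\mathfrak b)$, so that $H(R)=H(T/\mathfrak a)H(T/\mathfrak b)$. The quotient of $R$ by the $d+1$ elements $z_i\otimes1-1\otimes z_i$ is isomorphic to $T/(\mathfrak a+\mathfrak b)$ as a graded algebra. The lemma follows by applying \eqref{eq_linear} to these elements one at a time.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_harris}]
For an ideal $I\subset\C[z_1,\dots,z_d]$, let $I^h\subset T$ be its homogenization. Its part of degree $n$ is
$$\{z_0^nf(z_1/z_0,\dots,z_d/z_0):f\in I_{\le n}\},$$
which has dimension $\dim I_{\le n}$. Clearly $(I\cap J)^h=I^h\cap J^h$. For a homogeneous ideal $\mathfrak a$, put $q(\mathfrak a)=(1-t)^{d+1}H(T/\mathfrak a)$. Since $H(T)=(1-t)^{-d-1}$, we have $\delta_t(I)=1-q(I^h)$.

Counting dimensions in each degree gives
$$q(I^h\cap J^h)+q(I^h+J^h)=q(I^h)+q(J^h),$$
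while Lemma \ref{lem_diagonal} says that $q(I^h+J^h)\ge q(I^h)q(J^h)$. Therefore
\begin{align*}
\delta_t(I\cap J)&=1-q(I^h)-q(J^h)+q(I^h+J^h)\\
&\ge\big(1-q(I^h)\big)\big(1-q(J^h)\big)=\delta_t(I)\,\delta_t(J).\qedhere
\end{align*}
\end{proof}

To pass from ideals to the Gaussian measure, we average the functions $\rho_V$ over the degree.

\begin{lemma}\label{lem_average}
Let $I$ be an ideal, let $N\ge2$ and $t=1-1/N$, and put
$$\Phi(z)=(1-t)\sum_{n\ge0}t^n\rho_{I_{\le n}}(\sqrt Nz).$$
Then $\Phi(z)\le e^{-|z|^2}$ for every $z$, and $\int\Phi(z)\,dz=\pi^d\delta_t(I)$.
\end{lemma}

\begin{proof}
Let $X\sim\Po(N|z|^2)$. By Lemma \ref{lem_kernel}(ii),
$$\Phi(z)\le(1-t)\sum_{n\ge0}t^n\,\Prob(X\le n)=\E\,t^X=e^{-(1-t)N|z|^2}=e^{-|z|^2}.$$
By Lemma \ref{lem_kernel}(i), the integral of $\rho_{I_{\le n}}(\sqrt Nz)$ is $\pi^dN^{-d}\dim I_{\le n}$. Since $N^{-d}=(1-t)^d$, summing over $n$ gives the second statement.
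\end{proof}

With these tools we can prove the Gaussian bound.

\begin{proof}[Proof of Theorem \ref{thm_gauss}]
Let $D_j$ be the down-set that defines $\Omega_j$, and write $g_j(u)=U_ju+p_j$. For an integer $N\ge2$, let $t=1-1/N$ and
$$A_j=\{\alpha\in\Z_{\ge0}^d:\alpha/N\notin D_j\}.$$
This is an up-set. Let $I_j$ be the ideal of all polynomials $f$ for which $f(U_ju+\sqrt Np_j)$ is a linear combination of monomials $u^\alpha$ with $\alpha\in A_j$. Let $I=I_1\cap\dots\cap I_m$, and let $\Phi_N$ be the function that Lemma \ref{lem_average} associates to $I$. We estimate $\delta_t(I)$ from both sides as $N\to\infty$.

An invertible affine substitution preserves degrees, so
$$\delta_t(I_j)=(1-t)^d\sum_{\alpha\in A_j}t^{\alpha_1+\dots+\alpha_d}=\Prob(Y/N\notin D_j),$$
where $Y$ has independent coordinates with $\Prob(Y_l=a)=(1-t)t^a$. The vector $Y/N$ converges in distribution to a vector of independent standard exponential variables, which is the law of $(|z_1|^2,\dots,|z_d|^2)$ under $\gamma$. The boundary of a down-set has Lebesgue measure zero, since inside the open orthant it meets every line parallel to $(1,\dots,1)$ at most once. Hence $\delta_t(I_j)\to1-\gamma(\Omega_j)$. Repeated use of Theorem \ref{thm_harris} now gives
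\begin{equation}\label{eq_lower}
\liminf_{N\to\infty}\delta_t(I)\ge\prod_j\big(1-\gamma(\Omega_j)\big).
\end{equation}

Next, let $z=g_j(u)$ with $u\in\Omega_j$, so that $\sqrt Nz=U_j(\sqrt Nu)+\sqrt Np_j$. Since $I\subset I_j$, Lemma \ref{lem_kernel}(iii) applies to each space $I_{\le n}$ and yields
$$\Phi_N(z)\le\Prob(X/N\notin D_j),$$
where $X$ has independent coordinates $X_l\sim\Po(N|u_l|^2)$. The vector $X/N$ converges in probability to $(|u_1|^2,\dots,|u_d|^2)$, a point of the relatively open set $D_j$. So $\Phi_N\to0$ pointwise on $\bigcup_jg_j(\Omega_j)$. By Lemma \ref{lem_average} and dominated convergence,
$$\limsup_{N\to\infty}\delta_t(I)=\limsup_{N\to\infty}\pi^{-d}\int\Phi_N(z)\,dz\le\gamma\Big(\C^d\setminus\bigcup_jg_j(\Omega_j)\Big).$$
Together with \eqref{eq_lower}, this proves the inequality. The statement about planks follows because $\gamma(\{z:|z_1|\ge w\})=e^{-w^2}$.
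\end{proof}

\begin{proof}[Proof of Corollary \ref{cor_wishart}]
Write $X^{(l)}=L\xi^{(l)}$, where $L$ is a real $m\times m$ matrix and the $\xi^{(l)}$ are independent standard Gaussian vectors. For $l=1,\dots,\nu/2$, put $z^{(l)}=(\xi^{(2l-1)}+i\xi^{(2l)})/\sqrt2$. Then $z=(z^{(1)},\dots,z^{(\nu/2)})$ has law $\gamma$ on $\C^{m\nu/2}$, and
$$s_j=2\sum_{l=1}^{\nu/2}\big|(Lz^{(l)})_j\big|^2$$
is a positive semidefinite Hermitian form in $z$. Diagonalizing it, we see that $\{s_j<c_j\}$ is the image of a Reinhardt set under a unitary map. Since $\gamma$ is unitarily invariant, the corollary follows from Theorem \ref{thm_gauss}.
\end{proof}

\section{Concluding Remarks}

Theorems \ref{thm_ball} and \ref{thm_gauss} solve the partial covering problem for arbitrary complex planks in the ball and in Gaussian space. On the sphere we have only treated central planks, because the proof needs homogeneous polynomials. We expect that this restriction can be dropped.

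\begin{conjecture}\label{conj_sphere}
For $d\ge2$, arbitrary complex planks with $W=\sum_jw_j^2\le1$ leave uncovered a subset of $S$ of measure at least $(1-W)^{d-1}$.
\end{conjecture}

For $d=2$ this follows from the union bound, since $\langle z,a\rangle$ is then uniformly distributed in the unit disc. For $d=1$ there is no such statement, as a circle can be covered by discs of arbitrarily small total area.

We have not determined all the extremal configurations. For $d=1$, every family of disjoint discs inside $B$ is extremal.

\begin{question}
Let $d\ge2$ and $0<W<1$. Does equality in the first bound of Theorem \ref{thm_ball} force the planks to be central, with pairwise orthogonal normals?
\end{question}

Corollary \ref{cor_wishart} fails for $\nu=1$. For instance, let $X_1,X_2,X_3$ be the projections of a standard planar Gaussian vector onto three directions at $60^\circ$ to each other. Two of the strips $|X_j|<c$ meet in a rhombus of area $8c^2/\sqrt3$, and all three meet in a hexagon of area $2\sqrt3c^2$. By inclusion-exclusion,
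$$\Prob\big(\min_j|X_j|\ge c\big)-\prod_j\Prob(|X_j|\ge c)=\frac{6\sqrt3-12}{2\pi}\,c^2+O(c^3),$$
which is negative for small $c$. Our proof pairs up the degrees of freedom, and gives no information about the other odd values.

\begin{question}
Does Corollary \ref{cor_wishart} hold for every odd $\nu\ge3$?
\end{question}

Finally, it would be interesting to know whether the full torus symmetry of Reinhardt sets is needed in Theorem \ref{thm_gauss}.

\begin{question}
Let $K_1,\dots,K_m\subset\C^d$ be convex sets, each invariant under multiplication by complex numbers of modulus $1$. Is it true that
$$\gamma\Big(\C^d\setminus\bigcup_jK_j\Big)\ge\prod_j\big(1-\gamma(K_j)\big)?$$
\end{question}

For $m=2$ this is a case of the Gaussian correlation inequality, proved by Royen \cite{royen}.

\begin{thebibliography}{99}

\bibitem{arias} J. Arias-de-Reyna, Gaussian variables, polynomials and permanents, {\it Linear Algebra Appl.} {\bf 285} (1998), 107--114.

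\bibitem{bp} E. Bakaev and A. Polyanskii, Optimal partial plank coverings, preprint, 2026.

\bibitem{ball-sym} K. Ball, The plank problem for symmetric bodies, {\it Invent. Math.} {\bf 104} (1991), 535--543.

\bibitem{ball-complex} K. Ball, The complex plank problem, {\it Bull. London Math. Soc.} {\bf 33} (2001), 433--442.

\bibitem{bang} T. Bang, A solution of the ``plank problem'', {\it Proc. Amer. Math. Soc.} {\bf 2} (1951), 990--993.

\bibitem{bce} F. Barthe and D. Cordero-Erausquin, A Gaussian correlation inequality for plurisubharmonic functions, preprint, 2022.

\bibitem{berman} R. Berman, Bergman kernels and equilibrium measures for line bundles over projective manifolds, {\it Amer. J. Math.} {\bf 131} (2009), 1485--1524.

\bibitem{bezdek} K. Bezdek, Tarski's plank problem revisited, in {\it Geometry: Intuitive, Discrete, and Convex}, Bolyai Soc. Math. Stud. {\bf 24}, Springer, 2013, 45--64.

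\bibitem{gkp1} A. Glazyrin, R. Karasev and A. Polyanskii, Covering by planks and avoiding zeros of polynomials, {\it Int. Math. Res. Not.} (2023).

\bibitem{gkp2} A. Glazyrin, R. Karasev and A. Polyanskii, Extensions of polynomial plank covering theorems, {\it Bull. London Math. Soc.} {\bf 56} (2024).

\bibitem{harris} T. E. Harris, A lower bound for the critical probability in a certain percolation process, {\it Proc. Cambridge Philos. Soc.} {\bf 56} (1960), 13--20.

\bibitem{jp} Z. Jiang and A. Polyanskii, Proof of L\'aszl\'o Fejes T\'oth's zone conjecture, {\it Geom. Funct. Anal.} {\bf 27} (2017), 1367--1377.

\bibitem{khatri} C. G. Khatri, On certain inequalities for normal distributions and their applications to simultaneous confidence bounds, {\it Ann. Math. Statist.} {\bf 38} (1967), 1853--1867.

\bibitem{ortega} O. Ortega-Moreno, The complex plank problem, revisited, {\it Discrete Comput. Geom.} {\bf 71} (2024).

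\bibitem{rs} J. Ross and M. Singer, Asymptotics of partial density functions for divisors, {\it J. Geom. Anal.} {\bf 27} (2017), 1803--1854.

\bibitem{royen} T. Royen, A simple proof of the Gaussian correlation conjecture extended to some multivariate gamma distributions, {\it Far East J. Theor. Stat.} {\bf 48} (2014), 139--145.

\bibitem{serre} J.-P. Serre, {\it Local Algebra}, Springer, 2000.

\bibitem{sz} B. Shiffman and S. Zelditch, Random polynomials with prescribed Newton polytope, {\it J. Amer. Math. Soc.} {\bf 17} (2004), 49--108.

\bibitem{sidak67} Z. \v{S}id\'ak, Rectangular confidence regions for the means of multivariate normal distributions, {\it J. Amer. Statist. Assoc.} {\bf 62} (1967), 626--633.

\bibitem{sidak71} Z. \v{S}id\'ak, On probabilities of rectangles in multivariate Student distributions: their dependence on correlations, {\it Ann. Math. Statist.} {\bf 42} (1971), 169--175.

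\end{thebibliography}

\end{document}
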